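# Spectral convergence in geometric quantization — the case of arbitrary projective degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectrum of the $\bar\partial$-Laplacian of a compact Kähler manifold, suitably reparametrized, is a Lipschitz function of the Kähler potential for the supremum norm. This holds in every bidegree and for every power of the prequantum line bundle, with an absolute constant. We then show that every degeneration of polarized manifolds carries Kähler metrics whose $\bar\partial$-spectra converge to those of harmonic oscillators on polyhedral cones. Each Bohr–Sommerfeld fiber, singular or not, gives exactly one zero mode of the limit. Finally, we prove that the decay rates of small eigenvalues converge for all metrics with a continuous non-archimedean limit.

## 1. Introduction

Let $L$ be a prequantum line bundle on a closed symplectic manifold. A compatible complex structure gives the quantum Hilbert space $H^0(X,L^k)$. A Lagrangian fibration gives another one, with a basis indexed by the set $B_k$ of Bohr–Sommerfeld fibers, those on which $L^k$ has trivial holonomy. One expects the first space to converge to the second when the complex structure degenerates to the fibration. For toric manifolds this was proved in [BFMN].

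Hattori and Yamashita explained this convergence by a stronger fact: the whole $\bar\partial$-Laplacian converges to a sum of harmonic oscillators indexed by $B_k$. They proved this for nonsingular fibrations [HY1] and toric manifolds [HY2], and Hattori [Ha] proved it for K3 surfaces with nodal fibers. These proofs use an explicit description of the metric, and lower Ricci bounds at least for local models. We ask how much one needs to know about the metric, and what happens for general degenerations.

First we answer the former question. Let $X$ be a compact complex manifold of dimension $n$. Let $h$ be a positive metric on a holomorphic line bundle $L$, with curvature $-\sqrt{-1}\omega$. We denote by $\Delta^k$ the $\bar\partial$-Laplacian of $(\omega,h^k)$ on $L^k$-valued forms, and put
$$\ell_k(\lambda)=\int_\lambda^\infty\frac{d\mu}{\mu(\mu+nk)},\qquad\text{so that}\quad \ell_0(\lambda)=\frac1\lambda,\quad \ell_k(\lambda)=\frac1{nk}\log\Big(1+\frac{nk}\lambda\Big).$$

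**Theorem 1.1.** *Let $h$ and $h'=e^{-v}h$ be smooth positive metrics on $L$. Fix $k\ge0$ and a bidegree $(p,q)$. Let $\lambda_j,\lambda_j'$ be the $j$-th positive eigenvalues of the two operators $\Delta^k$ on $\Omega^{p,q}(X,L^k)$. Then for every $j$,*
$$|\ell_k(\lambda_j)-\ell_k(\lambda'_j)|\le5\operatorname{osc}v .$$
*For $k=0$ this holds for any two Kähler forms $\omega$ and $\omega+\sqrt{-1}\partial\bar\partial v$.*

There is no hypothesis on curvature, diameter or volume. Thus uniform convergence of potentials implies convergence of the Hodge spectrum in every degree. Combined with Kołodziej's estimate [Ko], the theorem also gives a uniform spectral gap on all forms for the metrics in a fixed class whose volume densities are bounded in $L^r$, $r>1$. For functions, bounds of this kind are due to Guo–Phong–Song–Sturm [GPSS].

Now we turn to degenerations. A *degeneration* is an algebraic family $(X_t,L)$ of connected polarized manifolds of dimension $n\geq1$, restricted to a small punctured disc. We put $T=-\log|t|$. Sections $s_0,\dots,s_N$ of $L^a$ without common zeros define the metric
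$$|u|_{h^0_t}=|u|\Big/\Big(\sum_j|s_j|^{2/T}\Big)^{T/2a}.\tag{1.1}$$
We call $(s_j)$ a *tropical system* if it satisfies the transversality conditions of Definition 4.1. After a base change, every degeneration has such systems (Proposition 4.7). The curvature of $h_t^0$ is then a Kähler metric with cone singularities along the zeros of the $s_j$, and we use the Friedrichs extension of its Laplacian.

As $t\to0$, the manifold $X_t$ collapses to a compact $n$-dimensional complex $B$. The general fibers are asymptotically Lagrangian tori. The singular fibers have the homotopy type of torus bundles over Stein manifolds. In Sections 4 and 5 we define finite sets $B_k\subset B_k'\subset B$, where $B_k$ consists of the Bohr–Sommerfeld points. For $b\in B_k'$ we define a harmonic oscillator $(\mathcal H_b,\Delta_b^k)$ on the tangent cone of $B$ at $b$.

**Theorem 1.2.** *Fix a tropical system and $k\ge1$, and let $t\to0$ through positive values.*

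1. *For the metrics $h_t^0$ we have compact convergence in the sense of Kuwae–Shioya,*
$$\big(L^2(X_t,L^k),\Delta^k\big)\longrightarrow\bigoplus_{b\in B_k'}(\mathcal H_b,\Delta^k_b).$$
*The kernel of $\Delta_b^k$ has dimension one if $b\in B_k$, and is zero otherwise.*
2. *Let $h_t$ be any smooth positive metrics with $\operatorname{osc}\log(h_t/h_t^0)\to0$. Then each eigenvalue on sections of $L^k$ converges to the corresponding eigenvalue of the same limit.*
3. *Suppose only that $\operatorname{osc}\log(h_t/h_t^0)=o(T)$. Then the first $\#B_k$ eigenvalues, zeros included, are at most $e^{-cT}$ for some $c>0$, and the next one is at least $e^{-o(T)}$.*

In particular $\dim H^0(X_t,L^k)\le\#B_k$. The inequality can be strict (Example 4.5). So in general the real quantization is the limit of the holomorphic sections together with the eigensections of exponentially small eigenvalue.

Our last result describes small eigenvalues for a much larger class of metrics. A *Fubini–Study family* is given by $|u|/(\sum|s_j|^2)^{1/2a}$, where the $s_j$ are algebraic sections of $L^a$ without common zeros. A family of smooth positive metrics $h_t$ is *admissible* if for every $\varepsilon>0$ some Fubini–Study family $h_t^\varepsilon$ satisfies $\operatorname{osc}\log(h_t/h_t^\varepsilon)\le\varepsilon T$ for small $t$.

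**Theorem 1.3.** *Let $h_t$ be admissible, and let $\lambda_j(t)$ be the $j$-th positive eigenvalue of $\Delta^k$ on $\Omega^{p,q}(X_t,L^k)$.*

1. *If $k\ge1$, then $a_j=\lim_{t\to0}T^{-1}\log^+(1/\lambda_j(t))$ exists.*
2. *If $k=p=q=0$, then $a_j=\lim_{t\to0}(T\lambda_j(t))^{-1}$ exists.*

*In both cases the $a_j$ are finite, tend to $0$ as $j\to\infty$, and are unchanged when the potentials change by $o(T)$.*

The rates in (1) are computed by torsion in the cohomology of models (Proposition 7.1). This is analogous to the description of small eigenvalues of Witten Laplacians by barcodes [LNV]. For curves with metrics restricted from the total space, eigenvalues of order $1/T$ were studied in [DY].

Li [Li] proved that, for polarized Calabi–Yau degenerations with essential skeleton of positive dimension, the Ricci-flat potentials divided by $T$ converge uniformly to a continuous semipositive non-archimedean metric. These families are therefore admissible, and (2) applies to them. We do not claim that they satisfy the hypotheses of Theorem 1.2.

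We explain the strategy of the proofs. For Theorem 1.1 we write the variation of the $L^2$ inner product as a sum of double commutators with $v$. The Kähler identities then move both derivatives from $v$ to the eigenform without producing Riemannian curvature. For functions and $k=0$, the resulting first variation formula is due to Apostolov–Jakobson–Kokarev [AJK], who used it to study extremal metrics.

Theorem 1.1 reduces the other results to convenient model metrics. For (1.1) we follow the localization scheme of [HY1, HY2]. The new points are the exclusion of concentration on singular fibers and the matching conditions there, which generalize the Kirchhoff conditions for graph-like manifolds [EP]. In the toric case (1.1) scales the whole symplectic potential, so our oscillators at boundary points are radial ones, whereas those of [HY2] have Neumann conditions.

Section 2 collects known facts, and Section 3 proves Theorem 1.1. Sections 4 and 5 describe the degenerations and their limit spaces. Sections 6 and 7 prove Theorems 1.2 and 1.3.

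**Notations.**

- Constants $c,C>0$ are independent of $t$, and $\asymp$ means equivalence up to such constants.
- For a section $u$ we put $\|u\|_{1}^2=\|u\|^2+\|\nabla u\|^2$.
- Braces denote anticommutators. The disc is shrunk whenever necessary.

## 2. Preliminaries

Let $\mathcal E_t,\mathcal E$ be closed nonnegative forms on Hilbert spaces $\mathcal H_t,\mathcal H$. Suppose that linear maps $\Psi_t$ from a dense subspace of $\mathcal H$ to $\mathcal H_t$ satisfy $\|\Psi_tf\|\to\|f\|$. One says $u_t\to f$ *strongly* if $\limsup_t\|u_t-\Psi_tf'\|\to0$ as $f'\to f$.

**Fact 2.1** ([KS]). *The associated spectral structures converge compactly if the following hold.*

- (C1) *If $\|u_t\|^2+\mathcal E_t(u_t)$ is bounded along a sequence $t\to0$, then a subsequence converges strongly to some $f$ with $\mathcal E(f)\le\liminf\mathcal E_t(u_t)$.*
- (C2) *$\mathcal E_t(\Psi_tf)\to\mathcal E(f)$ for all $f$ in a core of $\mathcal E$.*

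*In that case the eigenvalues converge with multiplicity. The spectral projections of bounded intervals with endpoints outside the limit spectrum converge compactly.*

Let $\partial$ be the $(1,0)$-part of the Chern connection, and $\Lambda$ the adjoint of $\omega\wedge$.

**Fact 2.2** (Kähler and Bochner–Kodaira–Nakano identities, [De]). *On $\Omega^{p,q}(X,L^k)$ we have*
$$[\Lambda,\partial]=\sqrt{-1}\,\bar\partial^*,\qquad[\Lambda,\bar\partial]=-\sqrt{-1}\,\partial^*,\qquad\{\partial,\partial^*\}=\Delta^k+k(n-p-q).$$

**Fact 2.3** (Hörmander; Ohsawa–Takegoshi; see [De]).

1. *Let $U$ be a Stein manifold with a flat Kähler form $\omega$. Let $\phi$ satisfy $|\phi|\le C$ and $\sqrt{-1}\partial\bar\partial\phi\ge\gamma\omega$. Then every $\bar\partial$-closed $L^2$ form $\alpha$ of type $(0,q)$, $q\ge1$, has a primitive of norm at most $e^C\gamma^{-1/2}\|\alpha\|$.*
2. *Let $U\subset\mathbb C^{n+1}$ be bounded and pseudoconvex. Let $s$ be holomorphic with $|s|\le1$ and $ds\ne0$ on $Y=\{s=0\}$. Then every holomorphic $f$ on $Y$ with $\int_Y|f|^2|ds|^{-2}\leq1$ has a holomorphic extension to $U$ whose $L^2$ norm is bounded by a constant depending only on $n$.*

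A *semistable model* of a degeneration is a projective extension $\pi:\mathcal X\to\{|t|<t_0\}$ such that $\mathcal X$ is smooth and $\mathcal X_0$ is reduced with simple normal crossings.

**Fact 2.4** ([KKMS]). *After a base change $t=\tau^e$, with $e$ as large as we like, and normalization, any projective model becomes semistable by blowing up an ideal supported on the central fiber.*

## 3. Variation of the spectrum

Let $v$ be a smooth real function, also regarded as a multiplication operator. Put
$$M=-kv+[\Lambda,\sqrt{-1}\,\partial\bar\partial v\wedge].$$

**Lemma 3.1.** *If $\alpha\in\Omega^{p,q}(X,L^k)$ satisfies $\|\alpha\|=1$ and $\Delta^k\alpha=\lambda\alpha$, then*
$$|\langle M\alpha,\alpha\rangle|\le5(\lambda+nk)\sup|v|.$$

*Proof.* As operators, $\partial\bar\partial v\wedge=\{\partial,[\bar\partial,v]\}$. Since $\Lambda$ commutes with $v$, Fact 2.2 gives
$$M=-kv-\{\bar\partial^*,[\bar\partial,v]\}+\{\partial,[\partial^*,v]\}.$$
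Let $Q$ be $\bar\partial$ or $\partial^*$. Then $Q^2=0$ and $\{Q,Q^*\}\alpha=\mu\alpha$, where $\mu=\lambda$ in the first case and $0\le\mu\le\lambda+nk$ in the second. Expanding the commutators, we get
$$\langle\{Q^*,[Q,v]\}\alpha,\alpha\rangle=\langle v\alpha,Q^*Q\alpha\rangle-\langle vQQ^*\alpha,\alpha\rangle-\langle vQ\alpha,Q\alpha\rangle+\langle vQ^*\alpha,Q^*\alpha\rangle.$$
The forms $Q^*Q\alpha$ and $QQ^*\alpha$ are orthogonal with sum $\mu\alpha$. Also $\|Q\alpha\|^2+\|Q^*\alpha\|^2=\mu$. So the right side has modulus at most $(\sqrt2+1)\mu\sup|v|$. Finally,
$$k+(\sqrt2+1)(2\lambda+nk)\le5(\lambda+nk).\qquad\square$$

*Proof of Theorem 1.1.* Adding a constant to $v$, we may assume $\sup|v|=\frac12\operatorname{osc}v$. For $\tau\in[0,1]$ the metric $e^{-\tau v}h$ is positive, with Kähler form $\omega_\tau=\omega+\tau\sqrt{-1}\partial\bar\partial v$.

Diagonalize $\sqrt{-1}\partial\bar\partial v$ with respect to $\omega_\tau$ at a point, with eigenvalues $\theta_i$. The logarithmic derivative of $e^{-k\tau v}|dz_I\wedge d\bar z_J|^2\omega_\tau^n$ is
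$$-kv+\sum_i\theta_i-\sum_{i\in I}\theta_i-\sum_{i\in J}\theta_i.$$
This is the eigenvalue of $M$ on $dz_I\wedge d\bar z_J$. Hence $\frac d{d\tau}\langle\alpha,\beta\rangle=\langle M\alpha,\beta\rangle$. Since $\bar\partial$ does not depend on $\tau$, we obtain $\frac d{d\tau}\bar\partial^*=[\bar\partial^*,M]$.

After conjugation by the pointwise square root of the metric, the Laplacians form an analytic family of self-adjoint elliptic operators. By the Rellich–Kato theorem, their eigenvalues and eigenforms are organized in analytic branches. The dimension of the kernel is constant, so each branch $\lambda(\tau)$ is either identically zero or positive.

Take a positive branch. Applying $\bar\partial^*$ or $\bar\partial^*\bar\partial$ to its eigenform, we obtain locally in $\tau$ a smooth family of unit forms $u$ with $\Delta^ku=\lambda u$ and $\bar\partial^*u=0$. Then $u'=\lambda^{-1/2}\bar\partial u$ is also a unit eigenform, and
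$$\dot\lambda=\langle[\bar\partial^*,M]\bar\partial u,u\rangle=\lambda\big(\langle Mu',u'\rangle-\langle Mu,u\rangle\big).$$
Lemma 3.1 gives $|\dot\lambda|\le5\lambda(\lambda+nk)\operatorname{osc}v$. Thus $\ell_k$ changes by at most $5\operatorname{osc}v$ along each branch. This bound is preserved when the eigenvalues are put in increasing order. For $k=0$ the argument does not use $L$. $\square$

## 4. Settings

### 4.1. Tropical systems

Let $\mathcal X$ be a semistable model and $\mathcal L$ a line bundle extending $L$. Let $D=\mathcal X_0+H=\sum D_i$ be a simple normal crossing divisor. The components of $\mathcal X_0$ are called *vertical*, and those of $H$ *horizontal*.

A *chart* is a small polydisc centered on $\mathcal X_0$, with coordinates $(z_i)_{i\in J}$ and $y$. Here $J=J_v\sqcup J_h$ indexes the vertical and horizontal components through the center, $D_i=\{z_i=0\}$, and $t=\prod_{J_v}z_i$. The chart is *maximal* if $\#J=n+1$. We write
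$$w_i=-T^{-1}\log|z_i|,\qquad R_i=e^{-2w_i},\qquad\theta_i=\arg z_i.$$
When global functions are needed, $|z_i|$ is replaced by a norm of the canonical section of $\mathcal O(D_i)$. This changes $w_i$ by $O(1/T)$.

**Definition 4.1.** Let $s_j$ be meromorphic sections of $\mathcal L^a$ with $\operatorname{div}s_j=\sum_i\nu_{ij}D_i$, where $\nu_{ij}\ge0$ for horizontal $i$. They form a *tropical system* if the following hold at the center of every chart.

- (T1) Some $s_j$ have $\nu_{ij}=0$ for all $i\in J_h$. In the fiber of $\Omega^1_{\mathcal X}(\log D)$, the logarithmic differentials of their ratios, together with $d\log t$, span the same space as the $d\log z_i$ ($i\in J_v$) and the $dy$.
- (T2) For each $i\in J_h$, some $s_j$ has $\nu_{ij}=1$ and $\nu_{i'j}=0$ for all other $i'\in J_h$.

Put $p_j=|s_j|^{2/T}/\sum_l|s_l|^{2/T}$. On $X_t\setminus H$, the Kähler form of (1.1) and the connection on $L^k$ are
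$$\omega_t=\frac{\sqrt{-1}}{aT}\sum_{j<l}p_jp_l\,d\log\frac{s_j}{s_l}\wedge\overline{d\log\frac{s_j}{s_l}},\qquad\nabla=d-\frac{\sqrt{-1}\,k}{a}\sum_jp_j\,d\arg s_j.\tag{4.1}$$
The second formula refers to the unit section obtained by normalizing a local holomorphic frame.

In a chart we have $0\le w_i\le1$ for $i\in J_v$, so $p_j\asymp\prod_{J_h}R_i^{\nu_{ij}}$. By (T1) and (T2), the metric on $X_t$ therefore satisfies
$$g_t\asymp\frac1T\Big(\sum_{J_v}|d\log z_i|^2+\sum_{J_h}R_i|d\log z_i|^2+|dy|^2\Big).\tag{4.2}$$
The error terms $|z_i|^2|d\log z_i|^2$ are absorbed because the chart is small and $|z_i|\le R_i$ for $T\geq2$.

A *stratum* $Z$ is a connected component of an intersection of some $D_i$ that is contained in $\mathcal X_0$. Let $I(Z)$ index the components containing $Z$, and let $Z^\circ$ be the complement in $Z$ of the smaller strata. A *monomial* is a function $t^e\prod s_j^{e_j}$ with integer exponents and $\sum e_j=0$.

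**Lemma 4.2.** *The monomials of order zero along all $D_i$, $i\in I(Z)$, give a proper immersion of $Z^\circ$ into a complex algebraic torus. In particular $Z^\circ$ is Stein, and every stratum contains a point stratum.*

*Proof.* By (T1) and (T2), the logarithmic differentials of monomials span $\Omega^1_{\mathcal X}(\log D)$ at the center of each chart. Their residues are integer vectors, which span $\mathbb Q^J$. At a point of $Z^\circ$, the monomials with zero residues therefore have differentials spanning $T^*Z^\circ$.

At a point of $Z\setminus Z^\circ$, some monomial has order zero on $I(Z)$ and positive order on $J\setminus I(Z)$. This gives properness. The last assertion follows by induction, since a Stein manifold of positive dimension is noncompact. $\square$

### 4.2. Bohr–Sommerfeld points

To a stratum $Z$ we attach the compact cell
$$B_Z=\Big\{w\in[0,\infty]^{I(Z)}\;;\;\sum_{i\text{ vertical}}w_i=1\Big\}.$$
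If $Z'\subset Z$, then $B_Z$ is the face of $B_{Z'}$ on which the additional coordinates vanish. Gluing the cells gives the complex $B$. For $b\in B$, let $Z_b$ be the stratum of the smallest cell containing $b$.

Put $\nu_j(w)=\sum_i\nu_{ij}w_i$, with $0\cdot\infty=0$, and
$$\Phi(w)=\frac1{2a}\log\sum_je^{-2\nu_j(w)},\qquad p_j(w)=e^{-2\nu_j(w)-2a\Phi(w)}.$$
In every chart, $p_j=p_j(w)(1+O(1/T))$.

On a maximal cell we fix a vertical index $i_0$ and use $(w_i)_{i\ne i_0}$ as coordinates. The *action variables* are $x_i=-\partial\Phi/\partial w_i$. They are linear functions of the $p_j(w)$.

**Lemma 4.3.** *In the variables $w_i$ ($i$ vertical) and $R_i$ ($i$ horizontal), the map $x$ is a smooth embedding of the compact maximal cell into $\mathbb R^n$.*

*Proof.* The function $\Phi$ is smooth in these variables. For horizontal $i$ we have $x_i=2R_i\,\partial\Phi/\partial R_i$, and $\partial\Phi/\partial R_i>0$ by (T2). So $x$ determines which $R_i$ vanish.

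On the face where exactly these vanish, the Hessian of $\Phi$ in the remaining $w_i$ is positive definite, by (T1) and (T2). Hence $x$ is injective. Its Jacobian is block triangular with invertible diagonal blocks. $\square$

Fix $b\in B$ and a vertical index $i_0\in I(Z_b)$. On $\mathcal X\setminus D$ consider the multivalued holomorphic section
$$\sigma_b=t^{-\gamma}\prod_js_j^{\,kp_j(b)/a}$$
of $L^k$, where $\gamma\in\mathbb R$ makes its order along $D_{i_0}$ zero. The constant multiples of the branches of $\sigma_b/|\sigma_b|$ form a unitary local system $\mathbb L_b$. By (4.1), its flat connection $\nabla^b$ satisfies on $X_t$
$$\nabla=\nabla^b-\sqrt{-1}\,\alpha_b,\qquad\alpha_b=\frac ka\sum_j\big(p_j-p_j(b)\big)\,d\arg s_j.\tag{4.3}$$
Thus $\nabla^b$ is the prequantum connection frozen at the fiber over $b$.

Let $\mathcal S_b$ be the direct image of $\mathbb L_b$ on $\mathcal X$. For a stratum $Z\subset Z_b$ put $V_b(Z)=\Gamma(Z,\mathcal S_b)$. This is the space of parallel sections on $U\setminus D$, for small neighborhoods $U$ of $Z$. It has dimension at most one, and the restriction maps are isometric.

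**Definition 4.4.** The point $b$ is *Bohr–Sommerfeld of level $k$*, written $b\in B_k$, if $V_b(Z_b)\ne0$. We write $b\in B_k'$ if $V_b(Z)\ne0$ for some point stratum $Z\subset Z_b$.

For a point stratum, $V_b(Z)\ne0$ is the usual condition $kx(b)\in\mathbb Z^n$. So $B_k'$ is finite by Lemma 4.3.

**Example 4.5.** For a constant toric family and the monomial basis, $B$ is identified with the Delzant polytope $P$, and $B_k=P\cap k^{-1}\mathbb Z^n$.

For the constant family $(\mathbb P^1,\mathcal O(1))$ and the sections $1,z,1-z$, the complex $B$ is a tripod. Its legs have coordinates $p_j\in[0,\frac13]$, and the Bohr–Sommerfeld condition is $kp_j\in\mathbb Z$. Hence $\#B_k=k+1$ for $k\equiv0,2\pmod3$. For $k\equiv1\pmod3$ we have $\#B_k=k+2>\dim H^0$.

### 4.3. Existence

In this subsection $T$ refers to the parameter before base change.

**Lemma 4.6.** *Let $h_t$ be admissible and $\varepsilon>0$. After a base change of degree $e\ge1/\varepsilon$, there are a semistable model $(\mathcal X,\mathcal L)$, a vertical $\mathbb Q$-divisor $E$, and a smooth metric on $\mathcal L+E$ with the following properties. Its curvature is a Kähler form on $\mathcal X$, and the induced metrics $h_t'$ on $L$ satisfy $\operatorname{osc}\log(h_t/h_t')\le2\varepsilon T$ for small $t$.*

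*Proof.* Start with a model carrying a relatively ample $\mathbb Q$-extension of $L$. Blow up the base ideal of the sections defining $h^\varepsilon_t$, and apply Fact 2.4.

On $\mathcal X$ these sections define a semiample $\mathbb Q$-extension $\mathcal A$ of $L$. Since we used only finite maps and blow-ups of vertical ideals, $L$ also has a relatively ample $\mathbb Q$-extension $\mathcal A'$. Take $\mathcal L+E=(1-\delta)\mathcal A+\delta\mathcal A'$ with $\delta>0$ small. The potential of a smooth metric on it differs from that of $h^\varepsilon_t$ by $O(\delta T)+O(1)$. $\square$

**Proposition 4.7.** *In this situation there is a tropical system on $\mathcal X$ with $\operatorname{osc}\log(h_t/h_t^0)\le3\varepsilon T$ for small $t$. In particular, every degeneration has a tropical system after base change.*

*Proof.* We use a Bertini argument of the kind used for tropical compactifications [LQ]. Take $a$ so large and divisible that $\mathcal M=a(\mathcal L+E)$ and all $\mathcal M(-D_i)$, for $D_i$ vertical, are relatively very ample. Choose $3n+2$ general sections of each of these bundles, and regard them all as sections of $\mathcal M$.

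Their horizontal divisors and $\mathcal X_0$ have simple normal crossings, and (T2) holds. At most $n$ horizontal divisors pass through a point of $\mathcal X_0$. By a dimension count, any $2n+2$ of the general sections of $\mathcal M$ generate its $1$-jets along $\mathcal X_0$. Their ratios supply the $dy$ in (T1), and the sections of $\mathcal M(-D_i)$ supply $d\log z_i$.

The number $N+1$ of sections is independent of $a$. The potential of $h^0_t$ differs from that of $h'_t$ by at most $a^{-1}T\log(N+1)+O(1)$, so it suffices to take $a$ large. $\square$

## 5. Limit spaces and their analysis

Fix $b$ and $i_0$ as above. Put $I=I(Z_b)$, $I_\infty=\{i\,;\,b_i=\infty\}$ and $m=\#I_\infty$. Let $Z\subset Z_b$ be a point stratum, and let $w'$ denote the $w_i$ with $i\in I(Z)\setminus(I_\infty\cup\{i_0\})$. The Taylor expansion of $\Phi$ at $b$ is
$$\Phi=(\text{affine in }w')+\tfrac12A_Z(w'-b',w'-b')+\sum_{I_\infty}c_iR_i+\cdots .$$
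Here $A_Z$ is positive definite, and the $c_i>0$ do not depend on $Z$. We rescale by
$$\xi=\sqrt T(w'-b'),\qquad\eta_i=2\sqrt{c_iTR_i}\quad(i\in I_\infty).$$

The *page* $\mathcal C_Z$ is the cone $\{\xi_i\ge0\ (i\notin I),\ \eta\ge0\}$. We equip it with the metric, measure and function
$$A_Z(d\xi,d\xi)+|d\eta|^2,\qquad d\mu=\det A_Z\,d\xi\prod\eta_i\,d\eta_i,\qquad q_b=\tfrac12A_Z(\xi,\xi)+\tfrac14|\eta|^2.$$
A curve stratum $Y\subset Z_b$ determines a *wall*. It is the face $\{\xi_j=0\}$ shared by the pages with $Z\in Y$, where $I(Z)=I(Y)\cup\{j\}$.

**Definition 5.1.** Put $\mathcal H_b=\bigoplus_ZL^2(\mathcal C_Z,\mu;V_b(Z))$. Let $\Delta^k_b$ be the operator of the form
$$\mathcal E_b(f)=\frac12\sum_Z\int\big(|df_Z|^2+(k^2|dq_b|^2-nk)|f_Z|^2\big)\,d\mu .$$
Its domain consists of the $f$ with $df_Z\in L^2$ and $|dq_b|f_Z\in L^2$ that satisfy the *wall condition*: for each $Y$, the traces $(f_Z)_{Z\in Y}$ lie almost everywhere in the image of $V_b(Y)\to\bigoplus_{Z\in Y}V_b(Z)$.

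This is a Kirchhoff condition if $V_b(Y)\ne0$, and a Dirichlet condition otherwise.

The gradient of $q_b$ is tangent to the walls and has $\mu$-divergence $n$. Integration by parts gives
$$\mathcal E_b(f)=\frac12\sum_Z\int|d(e^{kq_b}f_Z)|^2e^{-2kq_b}\,d\mu.\tag{5.1}$$
So $2\Delta_b^k$ is a Gaussian Laplacian, as in [HY2].

**Proposition 5.2.** *The operator $\Delta_b^k$ has compact resolvent, and $\ker\Delta_b^k=e^{-kq_b}V_b(Z_b)$.*

*Proof.* Regard each $\eta_i$ as the radius in $\mathbb R^2$. Compactness then follows from Rellich's theorem and the growth of $|dq_b|$.

By (5.1), the kernel is $e^{-kq_b}$ times the space of sections of $\mathcal S_b$ over the union of the strata of dimension at most one in $Z_b$. We extend such sections by induction on the dimension. Let $Z\subset Z_b$ have dimension $d\ge2$. A section over $Z\setminus Z^\circ$ is defined on a neighborhood of this set. It therefore gives a section near infinity of the locally constant sheaf $\mathcal S_b|_{Z^\circ}$.

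By Lemma 4.2, $Z^\circ$ has a strictly plurisubharmonic Morse exhaustion $\rho$, and its critical points have index at most $d$. Thus $Z^\circ$ is obtained from $\{\rho\ge c\}$ by attaching handles of index at least $d\ge2$. So $\{\rho\ge c\}$ is connected, and its fundamental group surjects onto $\pi_1(Z^\circ)$. Hence the section extends uniquely to $Z$. $\square$

Let $\mathcal D_b$ be the space of compactly supported Lipschitz elements of the domain with two further properties. They vanish near $\{\eta_i=0\}$ and near intersections of two walls. Near each wall $\{\xi_j=0\}$ they are independent of $\xi_j$.

**Lemma 5.3.** *$\mathcal D_b$ is a core of $\mathcal E_b$.*

*Proof.* Truncating the modulus and cutting off at infinity preserve the wall conditions. So we may assume that $f$ is bounded with compact support.

Next we multiply by logarithmic cut-off functions of each $\eta_i$, and of $\xi_j+\xi_{j'}$ for each pair of distinct $j,j'\notin I$. Their products agree along the walls, and their energy tends to zero, as in the plane.

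A partition of unity leaves a neighborhood of a single wall. There we mollify in the variables of the wall, replace $\xi_j$ by $\max(\xi_j-\delta,0)$, and mollify away from the wall. Each step preserves the wall condition and converges in $H^1$. $\square$

## 6. Compact spectral convergence

Until Section 6.3 we use the metrics $h^0_t$, and smooth sections with compact support in $X_t\setminus H$. Fact 2.2 gives
$$\mathcal E_t(u):=\|\bar\partial u\|^2=\tfrac12\big(\|\nabla u\|^2-nk\|u\|^2\big).$$

Fix a finite cover of $\mathcal X_0$ by charts, with disjoint maximal charts. Let $X_t^\delta$ be the union of the subsets of the maximal charts where all $w_i\ge\delta T^{-1/2}$. On this set all $|z_i|\le e^{-\delta\sqrt T}$. By (4.1) and (4.2) we have there, uniformly,
$$\begin{aligned}g_t&=(1+o(1))\big(T\operatorname{Hess}\Phi(dw,dw)+T^{-1}\operatorname{Hess}\Phi(d\theta,d\theta)\big),\\ \nabla&=d-\sqrt{-1}\,k\,x(w)\cdot d\theta+o(1).\end{aligned}\tag{6.1}$$
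The last error is measured by $g_t$.

### 6.1. Localization

**Proposition 6.1.** *For small $\delta$ we have $\int_{X_t\setminus X_t^\delta}|u|^2\le C(\delta+T^{-1/2})\|u\|_1^2$.*

*Proof.* First let $U$ be a nonmaximal chart. By Lemma 4.2 we may assume that some monomial $\phi$ is a unit on $\overline U$ with $\partial_y\phi\ne0$. The function $\rho=\log|\phi|$ is harmonic on $X_t\setminus H$, and $|d\rho|^2\ge cT$ on $U$ by (4.2).

Let $\chi$ be the product, over the horizontal components not meeting $U$, of cut-off functions equal to $1$ for $w_i\le1$ and to $0$ for $w_i\ge2$. Then $\chi=1$ on $U$ and $|d\chi|\le C$. On the support of $\chi$ we have $|d\rho|\le C\sqrt T$. Integration by parts gives
$$cT\int_U|u|^2\le\int\chi^2|u|^2\frac{|d\rho|^2}{1+\rho^2}=-\int\arctan\rho\,\langle d(\chi^2|u|^2),d\rho\rangle\le C\sqrt T\,\|u\|_1^2.$$

Now consider the slab $\{w_i\le\delta T^{-1/2}\}$ in a maximal chart. We move along segments on which $w_i$ increases by $T^{-1/2}$. If $i$ is vertical, we compensate by decreasing a vertical coordinate of size at least $1/(n+1)$. By (4.2), these segments have length $\asymp1$, and the volume density varies along them by a bounded factor. The one-dimensional Sobolev inequality for $|u|$ bounds the integral over the slab by $C\delta\|u\|_1^2$. $\square$

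Let $X_t^{\delta,r}\subset X_t^\delta$ be the union, over $b\in B'_k$ and the pages at $b$ with $V_b(Z)\ne0$, of the sets $\{|(\xi,\eta)|\le r\}$.

**Proposition 6.2.** *For $\delta,\varepsilon>0$ there is $r$ such that $\int_{X_t^\delta\setminus X_t^{\delta,r}}|u|^2\le\varepsilon\|u\|_1^2$ for all small $t$.*

*Proof.* Expand $u$ in a Fourier series in $\theta$. By (4.2) and (6.1), we have $\int_{X_t^\delta}W|u|^2\le C\|u\|_1^2$, where
$$W=T\min_{l\in\mathbb Z^n}\Big(\sum_{i\text{ vertical}}|l_i-kx_i|^2+\sum_{i\text{ horizontal}}R_i^{-1}|l_i-kx_i|^2\Big).$$
Suppose $W$ is bounded along a sequence of points with $t\to0$. Along a subsequence, $w$ tends to a point $b$ with $kx(b)=l\in\mathbb Z^n$. Lemma 4.3 shows that $\xi$ is bounded. For $i\in I_\infty$ we have $l_i=0$ and $x_i\asymp R_i$, so $TR_i$ is bounded too.

Hence the infimum of $W$ on $X_t^\delta\setminus X_t^{\delta,r}$ is as large as we like when $r$ is large and $t$ is small. $\square$

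### 6.2. Convergence of the quadratic forms

Fix $b\in B_k'$ and put $\kappa_t=(2\pi)^nT^{-(n+m)/2}$. We record three local descriptions, valid where $(\xi,\eta)$ is bounded.

**(a)** *The form $\alpha_b$ in (4.3) is bounded.* If $p_j(b)>0$, then $p_j-p_j(b)=O(T^{-1/2})$, and the arguments of ratios of such sections have gradient $O(\sqrt T)$. If $\nu_{ij}>0$ for some $i\in I_\infty$, then $p_j=O(R_i)=O(1/T)$, and $p_j|d\theta_i|\le C\sqrt{TR_i}\le C$.

**(b)** *Pages.* Consider the model (6.1) on a page with $V_b(Z)\ne0$. Its volume form, integrated over $\theta$, is $\kappa_t(1+o(1))\,d\mu$. Its metric in the $w$-directions tends to that of $\mathcal C_Z$. On the Fourier mode $l$, the angular derivatives contribute the potential
$$T(\operatorname{Hess}\Phi)^{-1}(l-kx,\,l-kx).$$
For $l=kx(b)$ this tends to $k^2|dq_b|^2$, and the mode agrees up to $o(1)$ with a section in $V_b(Z)$. For all other $l$ the potential is at least $cT$.

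**(c)** *Walls.* Let $K$ be a curve stratum $Y\subset Z_b$ with small discs around its point strata removed. We choose the discs so that $K$ meets each corresponding maximal chart in an annulus.

Take a smooth tubular neighborhood of $K$ in which the $D_i$, $i\in I(Y)$, are coordinate hyperplanes and $t$ is the product of the vertical coordinates. We choose it to agree with the maximal charts over the annuli. Let $W_0$ be a relatively compact open subset of the interior of the wall.

The part of $X_t$ over $W_0\times K$ is then identified with $W_0\times F$, where $F$ is a fixed $(n-1)$-torus bundle over $K$. By (4.2), its volume form is $\asymp T^{-1/2}\kappa_t$ times a fixed product measure. Its metric along $F$ is at most $C/T$ times a fixed metric.

The local system $\mathbb L_b$ is pulled back from $F$. Moreover $H^0(F,\mathbb L_b)=V_b(Y)$, because the monodromy around $D_{i_0}$ is trivial.

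*Proof of Theorem 1.2 (1).* For $f\in\mathcal D_b$, define $\Psi_tf=\kappa_t^{-1/2}f_Z(\xi,\eta)$ on the maximal charts. Near a wall, the $f_Z$ are restrictions of a single function with values in $V_b(Y)$. We use this function to continue $\Psi_tf$ over $W_0\times F$, and extend by zero elsewhere.

By (a), both $\Psi_tf$ and $\nabla\Psi_tf$ are $O(\kappa_t^{-1/2})$. The part of their support outside $X_t^\delta$ has volume $O((\delta+T^{-1/2})\kappa_t)$. Using (b) and letting $\delta\to0$, we obtain
$$\|\Psi_tf\|\to\|f\|,\qquad\mathcal E_t(\Psi_tf)\to\mathcal E_b(f).$$
Different points $b$ give disjoint supports. With Lemma 5.3, this proves (C2).

To prove (C1), let $\|u_t\|_1$ be bounded. By (b), on $X_t^{\delta,r}$ all Fourier modes except $l=kx(b)$ tend to zero in $L^2$. The remaining coefficient, multiplied by $\kappa_t^{1/2}$, is bounded in $H^1(\mu)$. Rellich's theorem and a diagonal argument give a subsequence with local $L^2$ limits $f_Z$ on all pages.

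By Propositions 6.1 and 6.2 no mass is lost, so $u_t\to f$ strongly. By (b) and weak lower semicontinuity,
$$\sum_{b,Z}\int\big(|df_Z|^2+k^2|dq_b|^2|f_Z|^2\big)\,d\mu\le\liminf\|\nabla u_t\|^2.$$

It remains to check the wall condition. Put $\tilde u_t=\kappa_t^{1/2}u_t$. By (a) and (c),
$$\int_{W_0\times F}|\nabla^b_F\tilde u_t|^2\le CT^{-1/2}$$
for the fixed metric and measure. The Poincaré inequality for $\mathbb L_b$ on the compact manifold $F$ shows that the $L^2$ distance from $\tilde u_t$ to $L^2(W_0;V_b(Y))$ tends to zero.

In the maximal chart of $Z\in Y$, (4.2) and (a) bound $\tilde u_t$ in $H^1$ with respect to $\xi_j$. Hence $\tilde u_t$ is uniformly $\frac12$-Hölder in $\xi_j$, with values in $L^2$ of the other variables. Over the annulus we have $\xi_j=O(T^{-1/2})$, so there $\tilde u_t$ converges to the trace of $f_Z$. This includes the case $V_b(Z)=0$, where $f_Z=0$.

These traces are therefore restrictions of one element of $L^2(W_0;V_b(Y))$. This proves (C1). Fact 2.1 and Proposition 5.2 complete the proof. $\square$

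### 6.3. General metrics

**Lemma 6.3.** *For fixed small $t$, the metric $h_t^0$ is a uniform limit of smooth positive metrics whose eigenvalues on sections of $L^k$ converge to those of $h_t^0$.*

*Proof.* We use the smoothing of cone metrics from [CGP]. Put $\beta=1/T$. The potential of $h_t^0$ is a smooth function of the point and of the variables $R_i=|z_i|^{2\beta}$, for horizontal $i$. Replace $R_i$ by $R_i^\epsilon=(|z_i|^2+\epsilon)^\beta$, using global norms. As $\epsilon\to0$, the new potentials converge uniformly, and smoothly away from $H$.

Consider a point lying on exactly the horizontal components $i\in I'$. Near it, compare the new curvature form with
$$g^\epsilon=g_{\rm Eucl}+\sum_{I'}(|z_i|^2+\epsilon)^{\beta-1}|dz_i|^2 .$$
The derivatives of the potential in the $R_i$, $i\in I'$, are positive by (T2). Its complex Hessian along $\bigcap_{I'}D_i$ is positive by (T1) and (T2). Terms containing $dR_i^\epsilon$ are small with respect to $g^\epsilon$. So, on a small neighborhood and for small $\epsilon$, the curvature is positive and uniformly equivalent to $g^\epsilon$.

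The maps $z_i\mapsto z_i(|z_i|^2+\epsilon)^{(\beta-1)/2}$ make $g^\epsilon$ uniformly equivalent to a Euclidean metric. Thus the Sobolev constants are bounded, and sections of bounded energy cannot concentrate near $H$. Their limits have finite energy, and lie in the Friedrichs form domain because $H$ has zero capacity. This gives (C1). Sections supported away from $H$ give (C2). $\square$

*Proof of Theorem 1.2 (2) and (3).* By Lemma 6.3 and Theorem 1.1, the kernel for $h^0_t$ has dimension $\dim H^0(X_t,L^k)$. The inequality of Theorem 1.1 also holds for the pair $h_t,h_t^0$ on sections. So (2) follows from (1).

For (3) it suffices, by the same inequality, to treat $h_t^0$. By (1), eigenvalue number $\#B_k+1$ is bounded below by a positive constant.

For $b\in B_k$, the section $\sigma_b$ has a single-valued branch near $Z_b$, and on $X_t$
$$\log|\sigma_b|=\text{const}+\frac{kT}{2a}\sum_jp_j(b)\log p_j .$$
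As a function of the probability vector $(p_j)$, the sum has a strict maximum at $(p_j(b))$. By Lemma 4.3, it has a strict local maximum at $b$ as a function on $B$.

Multiply $\sigma_b$ by a fixed cut-off function of the $w_i$ and $R_i$ that equals $1$ near $b$. The Rayleigh quotient of the result is at most $e^{-cT}$. These $\#B_k$ sections can be chosen with disjoint supports, so the min-max principle finishes the proof. $\square$

Fact 2.1 now gives the statement about quantum Hilbert spaces.

**Corollary 6.4.** *For the metrics $h_t^0$, the orthogonal projections onto $H^0(X_t,L^k)$ converge compactly to the projection onto $\bigoplus_{b\in B_k}\ker\Delta_b^k$ if and only if $\dim H^0(X_t,L^k)=\#B_k$.*

## 7. Small eigenvalues

### 7.1. Positive powers of $L$

Let $\pi:\mathcal X\to\{|t|<t_0\}$ be a semistable model, now with $H=\emptyset$. Let $\mathcal F$ be a Hermitian holomorphic vector bundle on $\mathcal X$. A Hermitian metric on the relative logarithmic tangent bundle induces metrics $g_{\log}$ on the $X_t$. In charts,
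$$g_{\log}\asymp\sum|d\log z_i|^2+|dy|^2.$$

**Proposition 7.1.** *Write the torsion of $(R^{q+1}\pi_*\mathcal F)_0$ as $\bigoplus_j\mathcal O/(t^{m_j})$, with $m_1\ge m_2\ge\cdots$ and $m_j=0$ for large $j$. Let $\mu_j(t)$ be the $j$-th positive eigenvalue of $\bar\partial^*\bar\partial$ on $\Omega^{0,q}(X_t,\mathcal F)$ for $g_{\log}$. Then*
$$\log^+(1/\mu_j(t))=2m_jT+O(\log T).$$

*Proof.* We call a family of maps *moderate* if their norms are $O(T^C)$. Cover $\mathcal X$, over a small disc, by finitely many charts on which $\mathcal F$ is trivial. Let $\check C$ be the Čech complex of $\mathcal F$.

By Grauert's coherence theorem, each cohomology group of $\check C$ is a finite sum of a free module and modules $\mathcal O/(t^m)$. Choose cocycles representing the generators. For each torsion generator $\zeta$, choose a cochain with coboundary $t^m\zeta$. We take all of these on a slightly larger cover, so that they are bounded.

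This defines a quasi-isomorphism $K\to\check C$. Here $K$ is a finite sum of shifts of the complexes $\mathcal O$ and $\mathcal O\xrightarrow{t^m}\mathcal O$. The nonzero singular values of $K_t^q\to K_t^{q+1}$ are the $|t|^{m_j}$ with $m_j>0$.

Let $\check C_t$ be the complex of $L^2$ holomorphic cochains on $X_t$, and $A_t$ the $L^2$ Dolbeault complex. A fixed partition of unity gives the usual chain map $\check C_t\to A_t$. The composite $\iota:K_t\to A_t$ is moderate. We claim that cocycles in its mapping cone have moderate primitives.

The intersections of charts with $X_t$ are Stein. They carry flat metrics equivalent to $g_{\log}$, and the bounded weight $T^{-2}\sum\log^2|z_i|+|y|^2$. By Fact 2.3 (1), $\bar\partial$ can be solved on them with constant $CT$. The Čech–Dolbeault diagram chase then gives moderate primitives in the cone of $\check C_t\to A_t$.

It remains to treat a cocycle of norm at most one in the cone of $K_t\to\check C_t$. The volume form of $g_{\log}$ is equivalent to the Euclidean one divided by $|d\pi|^2$. So Fact 2.3 (2) extends the cocycle to a cochain $e$ in the cone of $K\to\check C$. These extensions form a bounded set for the topology of locally uniform convergence.

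Write the differential of $e$ as $(\pi-t)e'$. Then $e'$ is a cocycle. It also stays in a bounded set, by the maximum principle on small discs on which $\pi$ is nonconstant.

The cone of $K\to\check C$ is an exact complex of Fréchet–Montel spaces. By the open mapping theorem, bounded sets of cocycles have bounded sets of primitives. Take such a primitive $e''$ of $e'$, and then one of the cocycle $e-(\pi-t)e''$. The restriction of the latter to $X_t$ is moderate on the supports of the partition of unity. This proves the claim.

Taking primitives of least norm gives a moderate contraction of the cone of $\iota$. Its components are a moderate chain map $\jmath:A_t\to K_t$ and moderate homotopies from $\iota\jmath$ and $\jmath\iota$ to the identity.

We finish with an argument of Gromov–Shubin [GS]. Write $1-\iota\jmath=\bar\partial G+G\bar\partial$. Suppose $u\perp\ker\bar\partial$ and $\|\bar\partial u\|\le\sqrt\mu\|u\|$. Then
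$$\|u\|\le T^C\operatorname{dist}(\jmath u,\ker d)+T^C\sqrt\mu\,\|u\|,\qquad\|d\jmath u\|\le T^C\sqrt\mu\,\|u\|.$$
Let $\mu$ be smaller than a suitable negative power of $T$. By min-max, $K_t$ has at least as many positive eigenvalues below $T^{C'}\mu$ as $A_t$ has below $\mu$. The same holds with the two complexes exchanged, and the proposition follows. $\square$

*Proof of Theorem 1.3 (1).* Take $\mathcal X,\mathcal L,E,h'_t$ and the degree $e$ from Lemma 4.6. Let $\rho_i$ be minus the logarithm of a norm of the canonical section of $\mathcal O(D_i)$. On $X_t$ we have $\rho_i=O(T)$, and $\partial\bar\partial\rho_i$ is the restriction of a smooth form on $\mathcal X$.

Add $\delta T^{-1}\sum\rho_i^2$ to the potential of $h'_t$, with $\delta>0$ small. This changes the potential by at most $\varepsilon T$. The new Kähler metric lies between $cT^{-1}g_{\log}$ and $Cg_{\log}$.

Put
$$\mathcal F=\Omega^p_{\pi}(\log\mathcal X_0)\otimes\mathcal L^k(\lfloor kE\rfloor).$$
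Rounding changes the metric on $L^k$ by a factor at most $Ce^{2T/e}\le Ce^{2\varepsilon T}$. So the $L^2$ norms on $\Omega^{p,\bullet}(X_t,L^k)$ and $\Omega^{0,\bullet}(X_t,\mathcal F)$ agree up to $\exp(C_k\varepsilon T+O(\log T))$. Here $C_k$ is independent of $\varepsilon$.

The positive eigenvalues of $\bar\partial^*\bar\partial$ are the min-max values of $\|\bar\partial u\|^2/\operatorname{dist}(u,\ker\bar\partial)^2$. Hence they agree up to a factor of the same form. The positive spectrum of $\Delta^k$ in degree $q$ is the union of those of $\bar\partial^*\bar\partial$ in degrees $q-1$ and $q$.

Theorem 1.1 and Proposition 7.1 now give a finitely supported sequence $(a_j^\varepsilon)$ such that
$$\limsup_{t\to0}\big|T^{-1}\log^+(1/\lambda_j(t))-a_j^\varepsilon\big|\le C_{n,k}\,\varepsilon\qquad\text{for all }j.$$
Letting $\varepsilon\to0$ shows that the limits $a_j$ exist, are finite, and tend to zero. Their invariance under changes of size $o(T)$ follows from Theorem 1.1. $\square$

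### 7.2. Functions

*Proof of Theorem 1.3 (2).* By Theorem 1.1 and Lemma 4.6, it suffices to treat restrictions of a Kähler form $\omega$ on a semistable model, and to show that only finitely many $a_j$ are then nonzero. A base change only multiplies $T$ by a constant. Let $D_1,\dots,D_r$ be the components of $\mathcal X_0$.

The $X_t$ are minimal submanifolds of constant volume in a compact part of $\mathcal X$. The Michael–Simon inequality [MS] therefore gives a uniform embedding $H^1\subset L^{2+\epsilon}$ for some $\epsilon>0$. So functions of bounded energy do not concentrate near the singular set of $\mathcal X_0$. If their energy tends to zero, they subconverge in $L^2$ to a function that is constant on each $D_i$. Thus all but the first $r$ eigenvalues, zero included, are bounded below by a positive constant.

The functions $f_i=\rho_i/T$ are bounded and converge to the indicator functions of the $D_i$. Let $\Theta_i$ be the smooth form in $2\pi c_1(\mathcal O(D_i))$ that equals $2\sqrt{-1}\partial\bar\partial\rho_i$ away from $D_i$. Then $T\Delta^0f_i=-\frac12\Lambda\Theta_i$ is bounded, and
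$$T\langle\Delta^0f_i,f_j\rangle\longrightarrow-\frac12\int_{D_j}\Theta_i\wedge\frac{\omega^{n-1}}{(n-1)!}.$$
The component of $f_i$ orthogonal to the first $r$ eigenfunctions has norm $O(1/T)$ and energy $O(1/T^2)$.

Since $\sum D_i$ is principal, it follows that $T$ times the first $r$ eigenvalues converge to the eigenvalues of the form
$$\pi\sum_{i<j}\operatorname{vol}(D_i\cap D_j)\,|c_i-c_j|^2\qquad\text{with respect to}\qquad\sum_i\operatorname{vol}(D_i)\,|c_i|^2.$$
The fiber $\mathcal X_0$ is connected, so exactly one of these vanishes. Hence $a_j$ exists and is finite for $j<r$, and $a_j=0$ for $j\ge r$. $\square$
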